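\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\Os}{O^{*}}
\newcommand{\own}{\operatorname{own}}
\newcommand{\nn}{\operatorname{nn}}
\newcommand{\Assign}{\textsc{Assign}}
\newcommand{\Eval}{\textsc{Eval}}

\title{Dynamic Nearest Neighbors in Planar Graphs\\ using Envelopes of Distance Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that exact nearest-neighbor search in a weighted undirected planar graph can be made fully dynamic at subpolynomial cost. After $n^{1+o(1)}$ preprocessing, we maintain a set of additively weighted sites under insertions and deletions in $n^{o(1)}$ expected amortized time, and report the site closest to any vertex in polylogarithmic time. The best previous exact bound known to us is $\OO(\sqrt n)$ per operation, due to Eppstein, Goodrich, and Mamano [LATIN 2018]. Subpolynomial bounds were known for approximate distances and for fixed sites.

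We start from the discovery of Zheng and Prigan that distance profiles along a face behave like pseudolines. This lets us maintain the lower envelope of the sites along a separator by overwriting few intervals. Our main new tool is a Voronoi data structure that supports such an overwrite without reading all the weights it changes.
\end{abstract}

\section{Introduction}
Let $G$ be a connected undirected planar graph with $n$ vertices and positive real edge lengths, and let $d_G$ be its shortest-path metric. Given a set $X\subseteq V(G)$ of \emph{sites} with weights $w:X\to\R$, define
\[
 \nn_X(v)=\min_{x\in X}\{w(x)+d_G(x,v)\}.
\]
In the \emph{dynamic nearest neighbor problem}, $G$ is fixed and may be preprocessed. Sites are then inserted and deleted, and a query at a vertex $v$ asks for $\nn_X(v)$ and a site attaining it.

In the Euclidean plane this is a classical problem. Agarwal and Matou\v{s}ek~\cite{AM95} obtained $O(n^{\varepsilon})$ update time with logarithmic query time. Chan~\cite{Cha10,Cha20} made all operations polylogarithmic, and Kaplan et al.~\cite{KMRSS20} extended his method to additive weights and other distance functions. In graphs, the problem also appears as that of maintaining a \emph{vertex-labeled distance oracle} under label changes~\cite{HLWY11}.

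For planar graphs, fast solutions have given up either exactness or updates. Laish and Mozes~\cite{LM19}, following \L\k{a}cki et al.~\cite{LOPSZ15}, support $(1+\varepsilon)$-approximate queries and label changes in polylogarithmic time. Evald, Fredslund-Hansen, and Wulff-Nilsen~\cite{EFW21} answer exact queries for fixed labels. Their bounds are within polylogarithmic factors of those for ordinary distance oracles, which are almost optimal~\cite{CGL23,MP26}. For exact queries together with updates, Eppstein, Goodrich, and Mamano~\cite{EGM18} achieve $\OO(\sqrt n)$ time per operation and $\OO(n^{3/2})$ space.\footnote{The notation $\OO(\cdot)$ suppresses a fixed power of $\log n$.} Charalampopoulos and Karczmarz~\cite{CK22} also allow the edges to change, again with polynomial update time.

If edge lengths may change, a cost of $n^{1/2-o(1)}$ per operation is necessary under the APSP conjecture~\cite{AD16}. Site updates seem to meet a similar obstacle, because one new site can become the nearest site of every vertex on a separator. This leaves a basic question: does exact dynamic nearest-neighbor search in planar graphs require polynomial time per operation?

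\subsection{Results}
We show that it does not.

\begin{theorem}\label{thm:main}
For every integer $1\le h\le\log n$, the graph $G$ can be preprocessed deterministically in $n^{1+O(1/h)}\log^{O(h)}n$ time and space so that any number of site sets can be maintained with
\begin{enumerate}
\item $n^{O(1/h)}\log^{O(h)}n$ expected amortized time per insertion or deletion,
\item $\OO(2^h)$ worst-case time per query, and
\item $n^{O(1/h)}\log^{O(h)}n$ additional space per site.
\end{enumerate}
All answers are exact. For $h=\lceil\log\log n\rceil$, preprocessing takes $n^{1+o(1)}$ time, updates take $n^{o(1)}$ time, and queries take $\OO(1)$ time.
\end{theorem}

Choosing $h$ near $\sqrt{\log n/\log\log n}$ instead bounds every operation by $2^{O(\sqrt{\log n\log\log n})}$. Randomness affects only the update time, and the bounds hold when updates depend on earlier answers.

\begin{corollary}\label{cor:apps}
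The following hold for $G$.
\begin{enumerate}
\item[(a)] There is an exact vertex-labeled distance oracle with $n^{1+o(1)}$ space and preprocessing time, $\OO(1)$ query time, and $n^{o(1)}$ expected amortized time per label change.
\item[(b)] After the same preprocessing, a closest pair between two changing vertex sets can be maintained in $n^{o(1)}$ expected amortized time per update.
\item[(c)] Given centers with quotas summing to $n$, a stable assignment of vertices to centers, with preferences given by distance, can be found in $n^{1+o(1)}$ expected time.
\end{enumerate}
\end{corollary}

Part (c) improves the $O(n^{3/2}\log n)$ bound of Eppstein, Goodrich, Korkmaz, and Mamano~\cite{EGKM17}.

The structural input comes from Zheng and Prigan~\cite{ZP26}, who built on work of Li and Parter~\cite{LP19}. List the distances from an arbitrary vertex to the vertices of one face, and subtract the first entry from all of them. Any two such lists cross at most once. Zheng and Prigan store upper envelopes of these lists to find farthest vertices and thereby compute the diameter. We use lower envelopes to summarize a changing set of sites in a fixed graph.

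\paragraph*{Earlier techniques}
Voronoi diagrams entered planar distance computation with Cabello~\cite{Cab19} and Gawrychowski et al.~\cite{GKMSW21}. Our test for locating a vertex relative to a trichromatic face is that of Gawrychowski, Mozes, Weimann, and Wulff-Nilsen~\cite{GMWW18}. Fast searches for the trichromatic face of three single sites appear in~\cite{BGMPW25,MP26}, and the last step of our search is a variant of these. We share profiles using the contraction idea of Das et al.~\cite{DKPW22}, and we handle deletions by Chan's scheme~\cite{Cha10,Cha20}. What is new is a Voronoi structure whose weights are known only implicitly and can be overwritten on whole intervals, together with its use for envelopes of profiles.

\subsection{Technical Overview}\label{sec:overview}
Fix $h$ and put $r=\max\{4,\lceil n^{1/h}\rceil\}$. We write $\Os(f)$ for $f\cdot r^{O(1)}\log^{O(h)}n$.

\paragraph*{Facial instances}
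Cutting along shortest-path separators reduces the problem to the following setting. A \emph{facial instance} of size $N=O(n)$ consists of two connected plane graphs $A$ and $B$ with at most $N$ vertices each, a path $s_1,\dots,s_b$ along a face of $A$, and a path $t_1,\dots,t_b$ along a face of $B$, where $b\le n$. Sites lie anywhere in $A$ and queries lie anywhere in $B$. The \emph{profile} of $x\in V(A)$ and the \emph{curve} of a site $x$ are
\[
 f_x(i)=d_A(x,s_i),\qquad F_x(i)=w(x)+f_x(i),\qquad i\in[b].
\]
A query at $v\in V(B)$ asks for
\begin{equation}\label{eq:query}
 \min_{i\in[b]}\Big\{\min_{x\in X}F_x(i)+d_B(t_i,v)\Big\}.
\end{equation}
Thus the sites matter only through the lower envelope of their curves.

\paragraph*{Envelopes of profiles}
A \emph{spliced profile} is a vector $\omega:[b]\to\R\cup\{\infty\}$ together with a partition of $[b]$ into intervals called \emph{pieces}. On each piece, $\omega$ equals $c+f_x$ for some vertex $x$ and some real $c$, or equals $\infty$. The operation \Assign{} overwrites a given interval with one new piece.

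The pseudoline property implies that two curves change order at most twice, so an envelope has linearly many pieces. A single update can still change all of them. We therefore spread the envelope over several vectors.

\begin{theorem}[Dynamic envelope]\label{thm:envelope}
After $\Os(N)$ preprocessing of a facial instance, one can maintain, for any changing site set $X$, a collection of $O(\log^2n)$ spliced profiles such that every finite piece is part of the curve of a current site, and the pointwise minimum of the collection is $\min_{x\in X}F_x$. An update takes $\Os(1)$ time and $\Os(1)$ calls to \Assign, both expected and amortized. The space and the number of pieces are $\Os(|X|)$.
\end{theorem}

\paragraph*{Voronoi diagrams under overwrites}
It remains to treat a spliced profile as additive weights on $t_1,\dots,t_b$. Let $\Eval(\omega,v)$ return $\min_i\{\omega(i)+d_B(t_i,v)\}$ and a piece attaining it.

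\begin{theorem}[Spliced Voronoi data structure]\label{thm:voronoi}
After $\Os(N)$ preprocessing of a facial instance, any number of spliced profiles, each initially $\infty$, can be maintained with $\Os(1)$ amortized time per \Assign, $\OO(2^h)$ time per \Eval, and $\Os(1)$ space per piece.
\end{theorem}

We represent a vector by an $r$-ary tree of height at most $h$ over its indices. Profiles share most of their subtrees, and an overwrite creates at most $2h$ new tree nodes. Each node stores a few faces of the Voronoi diagram of its own weights. For any query vertex, these faces rule out all but two children of the node, so a query explores at most $2^h$ leaves.

\paragraph*{Building a node}
The difficulty is to find these faces without reading the weights below the node. We treat the unknown face itself as a query. Its position relative to a face stored lower in the tree can be deduced from $O(\log n)$ ordinary queries. Hence the same descent finds the face, again through at most $2^h$ leaves.

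\subsection{Organization}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:algorithm} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:apps} from the two theorems above. Section~\ref{sec:profiles} studies profiles and proves Theorem~\ref{thm:envelope}. Section~\ref{sec:voronoi} proves Theorem~\ref{thm:voronoi}.

\section{Preliminaries}\label{sec:prelim}
Real numbers are only added, subtracted, and compared. We treat $\infty$ as a formal constant larger than every real, and compare expressions $a\cdot\infty+c$ lexicographically. Shortest paths need not be unique.

\paragraph*{Indices and blocks}
In each facial instance we repeat $s_b$ and $t_b$ until $b=r^m$ for some $1\le m\le h$. Then $4\le b\le rN$. The interval $[b]$ is a \emph{block}, and every block with more than one index is split into $r$ equal blocks, its \emph{children}. We also view $[b]$ as a cycle. An \emph{arc} is a cyclic interval, and $\langle i,j\rangle$ is the arc that runs forward from $i$ to $j$, including both.

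\paragraph*{Separators and shortest-path trees}
We use two published results.

\begin{theorem}[\cite{LT79,Tho04}]\label{thm:separator}
In a connected planar graph with $N$ vertices, one can find in $\OO(N)$ time at most three shortest paths whose removal leaves components with at most $N/2$ vertices each.
\end{theorem}

\begin{theorem}[\cite{Kle05}]\label{thm:mssp}
Let $s_1,\dots,s_b$ run along a face of a connected plane graph with $N$ vertices. There are shortest-path trees $T_i$ rooted at $s_i$ such that the total number of parent changes between consecutive trees is $O(N+b)$. The changes can be listed in $\OO(N+b)$ time.
\end{theorem}

\paragraph*{Contour order}
A \emph{dart} is an edge with a direction. A \emph{corner} is the angle between two consecutive darts leaving a vertex, and each corner lies in one face. Let $T$ be a rooted spanning tree of a plane graph, with a chosen corner at the root. List the darts leaving the root counterclockwise from this corner. After listing a dart to a child, recursively list the darts leaving that child counterclockwise, ending with the dart back to its parent. This is the \emph{contour order}; it is essentially the CCW-first order of~\cite{GKMSW21,ZP26}. Each corner has a position between two consecutive darts. The position of a non-root vertex is that of the dart from its parent.

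The order follows a closed walk around $T$. This walk crosses the fundamental cycle of a non-tree edge $e$ only at the two darts of $e$. So the corners between these darts are exactly those separated from the root corner by the cycle. We say that their faces are \emph{enclosed} by $e$. The duals of the non-tree edges form a spanning tree of the dual graph, the \emph{dual tree} of $T$.

\begin{lemma}\label{lem:trees}
Consider a sequence of $b$ rooted spanning trees of an $N$-vertex plane graph, with $M$ edge changes in total. After $\OO(N+M+b)$ preprocessing, distances from the root, depths, level ancestors, and contour positions in any of the trees can be reported in $\OO(1)$ time. If all dual trees have maximum degree three, an unknown face can be found by $O(\log N)$ tests of whether it is enclosed by a given non-tree edge, with $\OO(1)$ overhead.
\end{lemma}
\begin{proof}
Store the tree in a worst-case link-cut tree~\cite{ST83}, its cyclic contour order in a balanced search tree (as in~\cite{ZP26}), and its dual tree in a topology tree~\cite{Fre97}. Each change costs $\OO(1)$. Record all versions by persistence~\cite{DSST89}, and let a query keep its temporary writes in a scratch dictionary.

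A topology tree has height $O(\log N)$, and each cluster consists of one subcluster or of two joined by an edge. A test at that edge tells which subcluster contains the face.
\end{proof}

\section{Dynamic Nearest Neighbor Algorithm}\label{sec:algorithm}
The algorithm has three preprocessing steps, followed by the two operations.

\begin{enumerate}
\item \textbf{Decompose the graph.} Apply Theorem~\ref{thm:separator} to $G$, remove the paths, and recurse on each component. Call the graphs that occur in this recursion \emph{regions}.

\item \textbf{Cut along each path.} Let $P$ be a separator path of a region $K$. If $P$ has at least three vertices, duplicate its edges and inner vertices, and attach every other edge to the copy on its own side. This gives a connected plane graph $H$ with a new face bounded by two paths $P^L$ and $P^R$. If $P$ has at most two vertices, it already runs along a face, and we let $H=K$ and $P^L=P^R=P$. Identify each vertex of $K$ with its left copy.

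\item \textbf{Build the facial instances.} For each $\alpha,\beta\in\{L,R\}$, form the instance with $A=B=H$, $(s_i)=P^\alpha$, and $(t_i)=P^\beta$, both indexed in the order of $P$. Preprocess it by Theorems~\ref{thm:envelope} and~\ref{thm:voronoi}.

\item \textbf{Update.} Insert or delete the site $x$ in every instance whose region contains $x$.

\item \textbf{Query.} In every instance whose region contains $v$, call $\Eval(\omega,v)$ on each spliced profile maintained for the site set. Return the smallest value and the site of its piece.
\end{enumerate}

\subsection{Correctness}
By Theorem~\ref{thm:envelope}, the smallest value found in an instance is~\eqref{eq:query}. Every walk in $H$ projects to a walk of the same length in $G$. So every finite candidate is at least $w(x)+d_G(x,v)$ for the current site $x$ reported with it.

Conversely, let $x$ attain $\nn_X(v)$, and fix a shortest $x$--$v$ path. Let $K$ be the last region in the recursion that contains the whole path. The path visits the $i$-th vertex $p$ of some separator path $P$ of $K$, so
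\[
 d_G(x,v)=d_K(x,p)+d_K(p,v).
\]
Since $P$ is a shortest path in $K$, some shortest path from $x$ to $p$ follows $P$ after first meeting it. This path lifts to a path in $H$ that ends at the copy of $p$ on some side $\alpha$. The same holds for $v$ and some side $\beta$. In the instance $(\alpha,\beta)$ we therefore have $f_x(i)+d_B(t_i,v)\le d_G(x,v)$. Hence the algorithm returns $\nn_X(v)$.

\subsection{Running time}
Every vertex lies in $O(\log n)$ regions, and a region $K$ gives at most twelve instances of size $O(|V(K)|)$. Preprocessing thus takes $\Os(n)$ time and space. An update affects $O(\log n)$ instances and takes $\Os(1)$ expected amortized time. A query makes $O(\log^3n)$ calls to \Eval. For each site set we keep, in a dictionary, only the instances in which it has a site. This proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
For (a), keep one site set per label. For (b), use Eppstein's reduction~\cite{Epp95}, which maintains a bichromatic closest pair using amortized $O(\log^2n)$ nearest-neighbor operations per update, on several site sets.

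For (c), repeatedly match a closest pair consisting of an unassigned vertex and a center whose quota is not filled. This takes $O(n)$ updates in (b), and the matched distances are nondecreasing. Consider a vertex $v$ and a center $c$. Whichever happens first, the assignment of $v$ or the filling of $c$, happens at distance at most $d_G(v,c)$. So $v$ and $c$ cannot both strictly prefer each other.
\end{proof}

\section{Pseudolines and Lower Envelopes}\label{sec:profiles}
Fix a facial instance. This section concerns only the graph $A$.

\subsection{Weighted Profiles Cross at Most Twice}
The following is the pseudoline lemma of Zheng and Prigan~\cite{ZP26}, taken over all choices of the normalizing vertex. We include the short argument.

\begin{lemma}\label{lem:unimodal}
Let $x,y\in V(A)$ and $g=f_y-f_x$. Going around the cycle $[b]$, the function $g$ is nondecreasing from a minimum to a maximum, and nonincreasing from that maximum back to the minimum.
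\end{lemma}
\begin{proof}
Otherwise there are indices $p,q,p',q'$ in this cyclic order with
\[
 \max\{g(p),g(p')\}<\min\{g(q),g(q')\}.
\]
Take shortest paths from $y$ to $s_p$ and $s_{p'}$, and from $x$ to $s_q$ and $s_{q'}$. Their ends alternate on a face. So a path from $y$, ending at some $s_a$, meets a path from $x$, ending at some $s_c$. Exchanging their tails gives $f_x(a)+f_y(c)\le f_y(a)+f_x(c)$. This says $g(c)\le g(a)$, a contradiction.
\end{proof}

Give each site a distinct identifier when it is inserted. A site $y$ is \emph{below} a site $x$ at $i$ if $F_y(i)<F_x(i)$, with ties decided by identifier. By Lemma~\ref{lem:unimodal}, the indices where this happens form an arc. Hence two sites change order at most twice along $1,\dots,b$. The sequence of lowest sites among $k$ sites is then a Davenport--Schinzel sequence of order two, so their envelope has at most $2k-1$ pieces~\cite{SA95}.

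\subsection{Storing All Profiles}
A \emph{node} for a block $J$ represents a vector on $J$ up to an additive constant, normalized to vanish at $\min J$. If $|J|>1$, it stores for each child $J'$ a pointer to a node for $J'$ and the value of the vector at $\min J'$. An entry is recovered by adding these offsets along a downward path.

\begin{lemma}\label{lem:nodes}
In $\Os(N)$ time one can build $\Os(N)$ \emph{static nodes} that represent every profile $f_x$, and the zero vector, on every block. Distinct static nodes for the same block represent distinct normalized vectors.
\end{lemma}
\begin{proof}
Take the trees $T_i$ of Theorem~\ref{thm:mssp} in $A$. A vertex $x$ is \emph{active} for a block $J$ if $x=s_i$ for some $i\in J$, or if its parent in $T_i$ is not the same for all $i\in J$. Declare all vertices active for $[b]$. Summed over the blocks of one level, the number of active vertices is $O(N+b)$.

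If $x$ is not active for $J$, its profile on $J$ is that of its parent plus a constant. So on $J$ it differs by a constant from the profile of its nearest active ancestor in $T_{\min J}$.

Create one node for each block $J$ and each vertex $x$ active for $J$. Its pointer for a child $J'$ goes to the node of the nearest ancestor of $x$ in $T_{\min J'}$, possibly $x$ itself, that is active for $J'$. For each $J'$, we find all these ancestors by sorting the relevant vertices by contour position and sweeping with a stack. The offsets are differences of distances. By Lemma~\ref{lem:trees}, the total time is $\Os(N)$.

Add the zero nodes. Finally, work up from the singleton blocks, and merge nodes of the same block that have equal pointers and offsets.
\end{proof}

\begin{lemma}\label{lem:crossing}
Given two sites $x$ and $y$, the indices where $y$ is below $x$ can be found, as an arc, in $\Os(1)$ time.
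\end{lemma}
\begin{proof}
Let $g=f_y-f_x$. By Lemma~\ref{lem:nodes}, $g$ is constant on a block exactly when $x$ and $y$ have the same node there. So, given $i$, we can find the first $j>i$ with $g(j)\ne g(i)$ in $O(rh)$ steps. To do so, scan the maximal blocks of $[i,b]$ and descend into the first one on which $g$ is not identically $g(i)$. Call $j$ the \emph{next change} after $i$.

If $g$ is not constant, assume by symmetry that the next change after $1$ is upward. By Lemma~\ref{lem:unimodal}, $g$ rises, then possibly falls, and then possibly rises again without exceeding $g(1)$. The condition ``$g(i)\ge g(1)$ and the next change is upward'' therefore holds exactly on a prefix. On the remaining indices, the condition ``the next change is downward'' also holds exactly on a prefix. Two binary searches split $[b]$ into three monotone runs. One more binary search in each run compares $g$ with $w(x)-w(y)$.
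\end{proof}

\subsection{Maintaining the Envelope}
We need a simple form of a shallow cutting~\cite{Mat92}, obtained by random sampling as in~\cite{CS89}.

\begin{lemma}\label{lem:shallow}
There is a $\lambda=\Theta(\log^3n)$ with the following property. Let $L$ be a set of $k$ sites, where $r\lambda<k\le n$, let $I\subseteq[b]$ be an interval, and put $\tau=\lceil k/(r\lambda)\rceil$. In $\Os(k)$ expected time we can partition $I$ into at most $r\lambda$ intervals $I'$, each with a list $L'\subseteq L$, such that $|L'|\le k/r$ and, for each $i\in I'$, the list $L'$ contains the $\tau$ lowest sites of $L$ at $i$.
\end{lemma}
\begin{proof}
For a large constant $c$, set $\ell=\lceil c\log n\rceil$, $\sigma=\lceil c\ell r\log n\rceil$, and $\lambda=\lceil4\sigma\ell/r\rceil$. Draw $\ell$ independent samples, each of $\sigma$ sites chosen with replacement. Compute their lower envelopes on $I$ and overlay them. This gives at most $2\sigma\ell\le r\lambda$ intervals. On each interval $I'$, every sample has a single lowest site, which we call a \emph{reference}. Let $L'$ consist of the sites that are below some reference somewhere in $I'$.

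Fix a site $z$ and an interval on which more than $k/(\ell r)$ sites are somewhere below $z$. A sample misses all of these with probability at most $e^{-\sigma/(\ell r)}\le n^{-c}$. There are at most $nb^2=n^{O(1)}$ such pairs. No member of a sample is below that sample's reference on $I'$. So with high probability each reference contributes at most $k/(\ell r)$ sites, and $|L'|\le k/r$.

Now fix $i\in I$. A sample contains one of the $\tau$ lowest sites at $i$ with probability at most $\sigma\tau/k\le2\sigma/(r\lambda)\le1/2$. So with high probability, for every $i$ some sample misses them all. Then at least $\tau$ sites are below one reference at $i$, which implies that the $\tau$ lowest are in $L'$.

Using Lemma~\ref{lem:crossing}, we compare every site with every reference in $\Os(k)$ time. A sweep over the resulting arcs checks that every index has a reference with at least $\tau$ sites below it. We also check the list sizes, and repeat if either check fails.
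\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:envelope}]
We follow Chan's method of pruning and reinsertion~\cite{Cha10,Cha20}.

\paragraph*{Layers}
A \emph{layer} for a set $Y$ of sites is a tree of \emph{cells}, each consisting of an interval and a list. The root is $([b],Y)$. We build the tree level by level, using Lemma~\ref{lem:shallow} to refine every cell whose list has more than $r\lambda$ sites. Right after creating a level, we \emph{prune} each site that occurs in more than $2h\lambda^h$ of its lists. A pruned site is removed from the lists of that level but stays in the earlier ones.

Lists shrink by a factor $r$ per level, so there are at most $h$ levels below the root. The lists of level $j$ have total size at most $\lambda^j|Y|$. Hence at most $|Y|/(2h)$ sites are pruned per level, and at most $|Y|/2$ overall. Each site occurs in at most $\mu=1+2h^2\lambda^h=\Os(1)$ lists of the layer.

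The unpruned sites start out \emph{live} in the layer. The layer keeps one spliced profile. On the interval of each leaf, it is the lower envelope of the live sites in the leaf's list, or $\infty$ if there are none. Building the layer takes $\Os(|Y|)$ expected time and calls to \Assign. When a site stops being live, we recompute the at most $\mu$ leaves that contain it, at cost $\Os(1)$.

We build a further layer on the pruned sites, and so on. The resulting $O(\log n)$ layers form a \emph{bucket}. We keep buckets numbered $0,\dots,\lceil\log n\rceil$, so there are $O(\log^2n)$ layers in all. Every current site is live in exactly one of them.

\paragraph*{Updates}
To insert a site, find the least $j$ such that the new site and the live sites of buckets $0,\dots,j$ number at most $2^j$. Build a new bucket $j$ on these sites and empty the lower buckets. If $j>0$, then more than $2^{j-1}$ sites are new or move to a higher bucket. As usual~\cite{BS80}, the amortized cost is $\Os(1)$.

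To delete a site, first make it non-live. Then, in every layer, increment a counter at each non-leaf cell whose list contains it. When the counter of a cell reaches the value $\tau$ used to refine that cell, all sites of its list that are still live in that layer stop being live there. After all counters have been processed, these sites are reinserted. Reinsertion does not increment any counter.

A cell triggers at most once, causing at most $r\lambda\tau$ reinsertions after $\tau$ increments. A deletion causes $O(\mu\log^2n)$ increments. So it causes $\Os(1)$ amortized reinsertions, each of amortized cost $\Os(1)$. To keep the space $\Os(|X|)$, we rebuild everything whenever the deletions since the last rebuild outnumber the current sites.

\paragraph*{Correctness}
All finite pieces come from live sites, which are current. Let $x$ be the lowest current site at an index $i$, and consider the layer in which $x$ is live. We claim that $x$ is in the list of every cell of this layer whose interval contains $i$.

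The claim holds at the root. Suppose it holds for a cell with list $L$ and fails for the child that contains $i$. Since $x$ was not pruned, Lemma~\ref{lem:shallow} gives $\tau$ sites of $L$ below $x$ at $i$. They must all have been deleted since the layer was built. The cell has therefore triggered, and $x$ is not live in the layer, a contradiction.

So $x$ is in the list of the leaf that contains $i$, and the layer's spliced profile equals $F_x(i)$ there.
\end{proof}

\section{Spliced Voronoi Data Structure}\label{sec:voronoi}
We now turn to $B$. We attach to each node a small decision tree called a \emph{guide}. Section~\ref{ssec:guides} defines guides, Section~\ref{ssec:eval} uses them to answer queries, and Section~\ref{ssec:build} uses them to build further guides.

\subsection{Voronoi Cells and Chords}
Embed $B$ so that $t_1,\dots,t_b$ run counterclockwise along the outer face. Add \emph{terminals} $z_1,\dots,z_b$, the edges $z_it_i$, and an outer cycle $z_1z_2\cdots z_b$. Triangulate all inner faces, and call the result $B^+$. The added edges play no role in distances.

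Let $T_i$ now be the tree of Theorem~\ref{thm:mssp} in $B$ rooted at $t_i$. Let $T_i^+$ consist of $T_i$, the edge $z_it_i$, and the path $z_1\cdots z_b$. We root it at the outer corner of $z_i$, so its contour order starts with the dart toward the next terminal. The outer face is incident to only one non-tree edge, so the dual tree has maximum degree three. Thus all of Lemma~\ref{lem:trees} applies to the trees $T_i^+$.

Fix weights $\omega$ on a nonempty set $U\subseteq[b]$. The \emph{owner} $\own_U(v)$ of $v\in V(B)$ is the index $i\in U$ that minimizes $\omega(i)+d_B(t_i,v)$, with ties going to the smaller index. Every terminal $z_j$ is owned by $j$, whether or not $j\in U$. The \emph{Voronoi cell} of $j$ is the set of vertices it owns. A pair of distinct indices is a \emph{chord} if their cells are joined by an edge of $B^+$.

\begin{lemma}\label{lem:cells}
\leavevmode
\begin{enumerate}
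\item[(a)] If $U'\subseteq U$, and $v$ is a terminal or $\own_U(v)\in U'$, then $\own_{U'}(v)=\own_U(v)$.
\item[(b)] The cell of $j$ is a subtree of $T_j^+$ that contains the root.
\item[(c)] No two chords have four distinct ends that alternate around $[b]$.
\item[(d)] For every partition of $[b]$ into three nonempty arcs, some inner face has one vertex owned in each arc.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. For (b), if another index beats $j$ at the parent of $v$ in $T_j$, then by the triangle inequality it beats $j$ at $v$. By (b), a chord gives a path between two terminals inside their two cells. Alternating chords would give two disjoint paths in a disk with alternating ends, which proves (c). Part (d) is Sperner's lemma.
\end{proof}

\subsection{Guides}\label{ssec:guides}
Consider a node for a block $J$ with $|J|>1$. Its vector determines $\own_J$, since a common shift does not change owners. The guide of the node is defined recursively for a set $Q$ of children of $J$, starting with all $r$ of them.

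If $|Q|\le2$, the guide is a leaf storing $Q$. Otherwise, split $[b]$ into consecutive arcs $C_1,C_2,C_3$, without splitting any child, so that $C_1,C_2\subseteq J$ and each arc contains at least $\lfloor|Q|/3\rfloor$ members of $Q$. Store a face given by Lemma~\ref{lem:cells}(d) for $\own_J$. With it store its vertices $u_1,u_2,u_3$, their owners $j_c\in C_c$, and the weights of those owners that lie in $J$.

The three \emph{sides} of this face are $\langle j_1,j_2\rangle$, $\langle j_2,j_3\rangle$, and $\langle j_3,j_1\rangle$. They avoid $C_3$, $C_1$, and $C_2$, respectively. For each side, the guide continues with $Q$ minus its members in the avoided arc. At each step $|Q|-2$ drops to at most two thirds of its value. So the guide has depth at most $1+\log_{3/2}r$ and size $O(r^3)$.

A \emph{side oracle} for an unknown index $i^*$ receives a face stored at a node and returns one of its sides. It must return a side containing $i^*$ whenever the node's block contains $i^*$.

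\begin{lemma}[Descent]\label{lem:descent}
Suppose a node for a block containing $i^*$ and all nodes below it have guides. With $O(2^h\log r)$ calls to a side oracle we can list at most $2^h$ indices, one of which is $i^*$, together with their weights.
\end{lemma}
\begin{proof}
Follow the guide according to the oracle, and recurse into the at most two children stored at the leaf, accumulating offsets. A child containing $i^*$ is never discarded, because a side containing $i^*$ cannot avoid it.
\end{proof}

\subsection{Answering a Query}\label{ssec:eval}

\begin{lemma}\label{lem:eval}
Suppose a node for a block $J_0$ and all nodes below it have guides. For any $v\in V(B)$, the index $i^*=\own_{J_0}(v)$ and its weight can be found in $\OO(2^h)$ time.
\end{lemma}
\begin{proof}
It suffices to give a side oracle with $\OO(1)$ time per call, and then choose the best index listed by Lemma~\ref{lem:descent}. We use the test of~\cite{GMWW18}.

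Consider a face stored at a node whose block $J\subseteq J_0$ contains $i^*$, so that $\own_J(v)=i^*$. Let $U=\{j_1,j_2,j_3\}\cap J$, and compute $j_c=\own_U(v)$ from the stored weights. In the contour order of $T_{j_c}^+$, compare $v$ with the corner of the face at $u_c$. Return the side that starts at $j_c$ if $v$ comes first, and the side that ends at $j_c$ otherwise.

If $i^*\in U$, then $i^*=j_c$ and both answers are right. So assume $i^*\notin U$. For $a=1,2,3$, let $R_a$ be the path in $T_{j_a}^+$ from the root to $u_a$. It lies in the cell of $j_a$ under both $\own_J$ and $\own_U$. The three paths, extended to a common point inside the face, cut the disk into three sectors, one for each side.

The path in $T_{i^*}^+$ from $z_{i^*}$ to $v$ lies in the cell of $i^*$ under $\own_J$, so it avoids all three paths. Hence $v$ lies on none of them and is in the same sector as $z_{i^*}$. The path in $T_{j_c}^+$ from the root to $v$ lies in the cell of $j_c$ under $\own_U$, so it avoids the two paths $R_a$ with $a\ne c$. It leaves $R_c$ once and does not return. Thus it ends in the sector that it enters on leaving $R_c$, and the contour comparison identifies this sector.
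\end{proof}

\subsection{Building a Guide}\label{ssec:build}
Fix a node for a block $J$, and suppose all nodes below it have guides. Fix arcs $C_1,C_2,C_3$ as in Section~\ref{ssec:guides}. Let $Z$ be a face given by Lemma~\ref{lem:cells}(d), and let $i^*\in C_1$, $k_2\in C_2$, $k_3\in C_3$ be the owners of its vertices under $\own_J$. We do not know $Z$. Suppose for now that we know the child $J^*\subseteq C_1$ of $J$ that contains $i^*$.

Cut the cycle $[b]$ just after $C_2$. In this subsection indices are compared in the resulting linear order, so that $k_3<J^*<k_2$. For a block $J'\subseteq J^*$ put
\[
 U(J')=J'\cup(J\setminus J^*).
\]
Given the node for $J'$ and its offset, we can evaluate $\own_{U(J')}$ at any vertex in $\OO(r2^h)$ time. We apply Lemma~\ref{lem:eval} to $J'$ and to the other children of $J$.

If $i^*\in J'$, then by Lemma~\ref{lem:cells}(a) the vertices of $Z$ keep their owners under $\own_{U(J')}$. So $\{i^*,k_2\}$ and $\{i^*,k_3\}$ are chords there. Since no chord crosses them, every chord $\{i,j\}$ of $\own_{U(J')}$ with $i\in J'$ satisfies
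\begin{equation}\label{eq:chords}
\begin{aligned}
 j>J'&\ \Longrightarrow\ i^*\le i,\\
 j<J'&\ \Longrightarrow\ i^*\ge i,\\
 j\in J'&\ \Longrightarrow\ \text{$i^*$ is not strictly between $i$ and $j$.}
\end{aligned}
\end{equation}

\begin{lemma}[Finding the owner]\label{lem:owner}
There is a side oracle for $i^*$, for the nodes at and below $J^*$, that takes $\OO(r2^h)$ time per call.
\end{lemma}
\begin{proof}
Consider a face stored at a node for $J'\ni i^*$, with vertices $u_c$ and owners $j_c=\own_{J'}(u_c)$. Evaluate $\own_{U(J')}$ at the three vertices. Call $u_c$ \emph{kept} if its new owner lies in $J'$. By Lemma~\ref{lem:cells}(a), that owner is then $j_c$.

If all three vertices are kept, the least and the greatest of the $j_c$ form a chord. By~\eqref{eq:chords}, $i^*$ lies in the side that runs from the greatest to the least, and we return that side.

Otherwise we establish, for each $c$, either $i^*\le j_c$ or $i^*\ge j_c$. There are three cases.
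\begin{enumerate}
\item If $j_c\notin J'$, the answer is known, because $i^*\in J'$.
\item If $u_c$ is kept, an edge of the face joins it to a vertex that is not kept. This is a chord from $j_c$ to an index outside $J'$, and~\eqref{eq:chords} applies.
\item If $j_c\in J'$ and $u_c$ is not kept, consider the path in $T_{j_c}^+$ from the root to $u_c$. Under $\own_{J'}$, all of it is owned by $j_c$. So under $\own_{U(J')}$, each of its vertices is owned by $j_c$ or by an index outside $J'$. The root is of the first kind and $u_c$ is of the second. A binary search with level ancestors finds an edge joining the two kinds, and~\eqref{eq:chords} applies again.
\end{enumerate}
The three comparisons determine a side that contains $i^*$. We have used $O(\log n)$ evaluations of $\own_{U(J')}$.
\end{proof}

\begin{lemma}[Finding the face]\label{lem:face}
Given $i^*$ and its weight, $Z$ can be found in $\OO(r2^h)$ time.
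\end{lemma}
\begin{proof}
Use the owners for $U(\{i^*\})$ and the tree $T=T_{i^*}^+$. Let $D$ be the cell of $i^*$, which is a rooted subtree of $T$. Let $\zeta$ be the corner of $Z$ at its vertex in $D$.

A dart \emph{exits} if its tail is in $D$ and its head is not. An exiting dart extends to a path from $z_{i^*}$ to the terminal of its head's owner, lying in these two cells. Two such paths with different ends share a prefix and are disjoint after it. So, in contour order, the owners of the heads of the exiting darts move monotonically around the cycle $[b]$, starting just after $i^*$. The two darts that form $\zeta$ are consecutive exiting darts, and their heads are owned by $k_2>i^*$ and $k_3<i^*$. It follows that an exiting dart precedes $\zeta$ if and only if its head's owner is greater than $i^*$.

Next consider a dart whose tail is outside $D$. The tree path to its tail leaves $D$ by an exiting dart, which we find by binary search. The corner $\zeta$ is not in the subtree below that exiting dart. So the two darts lie on the same side of $\zeta$ in contour order.

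We can now test whether a non-tree edge $e$ encloses $Z$. If both ends of $e$ are in $D$, its fundamental cycle lies in $D$. Every other cell is connected and reaches the outer face, so $e$ encloses no vertex of another cell, and hence does not enclose $Z$. Otherwise, each dart of $e$ exits or has its tail outside $D$. We compare both darts with $\zeta$, and $e$ encloses $Z$ exactly when $\zeta$ lies between them.

Each test uses $O(\log n)$ evaluations of owners. By Lemma~\ref{lem:trees}, $O(\log n)$ tests find $Z$.
\end{proof}

\begin{lemma}\label{lem:guide}
If all nodes below a node have guides, its own guide can be built in $\OO(r^54^h)=\Os(1)$ time.
\end{lemma}
\begin{proof}
We need $O(r^3)$ faces. For each, try every child of $J$ inside $C_1$ as $J^*$. Run Lemma~\ref{lem:descent} with the oracle of Lemma~\ref{lem:owner}, and run Lemma~\ref{lem:face} on every listed index. With a wrong child or a wrong index, these procedures still stop within the same time bounds, and their output is arbitrary. With the right ones they output $Z$. We recognize a valid output by checking that it is an inner face and evaluating $\own_J$ at its vertices. Each face costs $\OO(r\cdot2^h\cdot r2^h)$ time.
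\end{proof}

\subsection{Proving Theorem~\ref{thm:voronoi}}
\begin{proof}
We combine the shared nodes with the guides.

\paragraph*{Preprocessing}
Build $B^+$, the structures of Lemma~\ref{lem:trees}, and the static nodes of Lemma~\ref{lem:nodes}. Give guides to the static nodes from the bottom up, using Lemma~\ref{lem:guide}. This takes $\Os(N)$ time.

\paragraph*{Representation}
A spliced profile consists of a search tree of its pieces, a node for $[b]$, and an offset. A block that lies inside one piece uses the static node of that piece's profile. For an infinite piece it uses the zero node with offset $\infty$. A block that meets several pieces has a private node with its own guide. There are $O(h)$ private nodes per piece, so the space is $\Os(1)$ per piece.

\paragraph*{Operations}
Consider an \Assign{} on an interval $I$. Blocks disjoint from $I$ keep their nodes. Blocks inside $I$ use static nodes, and their old private nodes are discarded at a cost charged to their creation. At most two blocks on each level meet $I$ without lying inside it. We create new nodes and guides for these from the bottom up. This takes $\Os(1)$ time by Lemma~\ref{lem:guide}.

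For \Eval, apply Lemma~\ref{lem:eval} to the node for $[b]$, and look up the piece that contains the returned index. This takes $\OO(2^h)$ time.
\end{proof}

\section{Conclusion}
Exact nearest neighbors in an undirected planar graph can be maintained with subpolynomial update time and polylogarithmic query time, after almost-linear preprocessing. Three questions remain open.
\begin{enumerate}
\item \textbf{Polylogarithmic updates.} A query may branch at every level of our trees, which forces them to be shallow and wide. Can all operations be polylogarithmic, as in the Euclidean plane? Can the update bound be made deterministic and worst-case?
\item \textbf{Directed graphs.} Our reduction needs shortest paths that meet a separator path in a single subpath. This fails for directed graphs, which our theorem does not cover.
\item \textbf{The worst-served vertex.} Can $\max_v\nn_X(v)$ be maintained in subpolynomial time? Handling insertions alone would give exact farthest-first traversals of planar graphs in almost-linear time.
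\end{enumerate}

\subsection*{AI Methodology}
The results and the text of this paper were produced by an AI model. The proofs have not been independently refereed.

\end{document}
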